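\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mP}{\mathcal{P}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\begin{abstract}
Sato and Yasuhara found a normal form in the link concordance groups of Donald and Owens. To compare two normal forms, one must decide whether two links are concordant. We prove that for links in homology spheres this problem is unsolvable: no algorithm decides whether a two-component link is slice, in either the smooth or the topological category. The proof rests on a new concordance invariant whose value is a group. Every perfect group with a balanced presentation occurs as its value on a link that is slice in a homology ball.
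\end{abstract}

\title[Undecidability of link concordance]{Undecidability of concordance for links in homology spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

A {\it link} is an ordered oriented link $L$ in an oriented integral homology $3$-sphere $Y$, and $E(L)$ is its exterior. As input to an algorithm, $(Y,L)$ is given by a surgery diagram. By Freedman's theorem, $Y$ bounds a compact contractible topological $4$-manifold, unique up to homeomorphism \cite{FQ}. This manifold takes the place of the $4$-ball.

\begin{dfn}[cf.\ {\cite[Section 1]{Davis}}]
A link $L\subset Y$ is {\it slice} (resp.\ {\it smoothly slice}) if its components bound disjoint locally flat (resp.\ smooth) disks in a compact contractible topological (resp.\ smooth) $4$-manifold with boundary $Y$. Links $L\subset Y$ and $L'\subset Y'$ are {\it concordant} if there is a topological homology cobordism $W$ from $Y$ to $Y'$ such that
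\begin{itemize}
\item corresponding components of $L$ and $L'$ cobound disjoint locally flat annuli in $W$, and
\item both $\pi_1(Y)\to\pi_1(W)$ and $\pi_1(Y')\to\pi_1(W)$ are surjective.
\end{itemize}
\end{dfn}

Davis calls this relation strong concordance. A link is slice exactly when it is concordant to a trivial link in $S^3$. For links in $S^3$ the relation is ordinary topological concordance \cite{Davis}.

Sato and Yasuhara \cite{SY} proved that the concordance groups of Donald and Owens \cite{DO} have unique prime decomposition, apart from the knot concordance summand. They also showed that two representatives of a class with the fewest components are concordant in the ordinary sense. Their normal form thus leads back to a basic question: can concordance of links be decided? Important obstructions can be. For example, it is decidable whether all Milnor invariants of a link in $S^3$ vanish \cite[Theorem F]{IIKM}. Our main result answers the question for links in homology spheres.

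\begin{thm}[Undecidability Theorem]\label{thm:main}
There is a computable sequence of two-component links $L_n\subset Y_n$ with the following properties.
\begin{itemize}
\item[(1)] Each $L_n$ bounds disjoint smooth disks in a smooth homology ball, and its zero surgery is $\#^2(S^1\times S^2)$.
\item[(2)] For each $n$, either $L_n$ is smoothly slice, or it is neither slice nor concordant to a link in $S^3$.
\item[(3)] The set of $n$ for which $L_n$ is slice is not recursive.
\end{itemize}
In particular, sliceness, smooth sliceness and concordance of links in homology spheres are all undecidable.
\end{thm}

By (1), no obstruction to sliceness in a homology ball can be used here. Nor can Whitney towers of a fixed height separate a link from the links in $S^3$ \cite[Theorem 1.2]{Davis}. We use an invariant of another kind.

Write $\gamma_k\pi$ for the lower central series of a group $\pi$, and $\gamma_\omega\pi$ for its intersection. An $m$-component link $L$ is a {\it homology boundary link} if $\pi=\pi_1(E(L))$ surjects onto a free group of rank $m$. For such a link, set
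\[
G(L):=(\pi/\gamma_\omega\pi)\big/\nc{\text{meridians of }L}.
\]
This is the group presented by the pattern of $L$, in the sense of Cochran and Levine \cite{CL}. For links in $S^3$ it is always trivial.

\begin{thm}[Invariance Theorem]\label{thm:inv}
Let $L$ and $L'$ be homology boundary links.
\begin{itemize}
\item[(1)] If $L$ is slice, or is concordant to a link in $S^3$, then $G(L)$ is trivial.
\item[(2)] If $L$ and $L'$ are concordant, then $G(L)\cong G(L')$.
\end{itemize}
\end{thm}

\begin{prop}\label{prop:real}
From a presentation $P=\langle x_1,\dots,x_m\mid r_1,\dots,r_m\rangle$ of a perfect group $G$, one can compute an $m$-component homology boundary link $L_P$ with $G(L_P)\cong G$. Its zero surgery is $\#^m(S^1\times S^2)$, and it bounds disjoint smooth disks in a smooth homology ball with fundamental group $G$.
\end{prop}

Thus {\it $L_P$ is slice if and only if $P$ presents the trivial group}.

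\begin{remark}
Taubes \cite{Taubes} found a homology sphere that bounds a smooth homology ball but no smooth contractible manifold. The links $L_P$ with $G\neq1$ behave in the same way even topologically. Moreover, $G(L)$ does not change when $Y$ is replaced by $Y\#Y'$, since $\pi_1(Y')$ is perfect. Hence no link in $Y\#Y'$ that contains such an $L_P$ as a sublink is slice.
\end{remark}

Undecidability persists when the ambient smooth $4$-manifold is fixed, if we allow it some second homology.

\begin{thm}\label{thm:fixed}
Let $X_0=\bigl(\natural^3(S^2\times D^2)\bigr)\#(S^2\times S^2)\#(S^2\times S^2)$. No algorithm decides whether ten disjoint knots in $\partial X_0$ bound disjoint smooth disks in $X_0$. The same holds for locally flat disks.
\end{thm}

Let $F$ be the free group on $x_1,\dots,x_m$. A group $\Gamma$ is {\it parafree of rank $m$} if $\gamma_\omega\Gamma=1$ and $\Gamma/\gamma_k\Gamma\cong F/\gamma_kF$ for all $k$. The algebraic statement behind our theorems is the following.

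\begin{thm}\label{thm:alg}
Let $\Gamma$ be a finitely generated parafree group of rank $m$, and let $\iota\colon F\to\Gamma$ induce an isomorphism on $H_1$. Then $F/\nc{A}\to\Gamma/\nc{\iota(A)}$ is injective for every subset $A\subset F$.
\end{thm}

Besides classical results, we rely on two recent preprints. The first is by Ionin, Ivanov, Kuzminskiy and Mikhailov. The second is used only for Theorems~\ref{thm:main} and \ref{thm:fixed}.

\begin{thm}[{\cite[Corollary B.2]{IIKM}}]\label{thm:IIKM}
A finitely generated parafree group $\Gamma$ has a finite classifying space and cohomological dimension at most $2$, and $H_j(\Gamma;\Z)=0$ for $j\geq2$.
\end{thm}

\begin{thm}[{\cite[Theorem B]{TR}}]\label{thm:TR}
No algorithm decides whether a presentation with two generators and two relators presents the trivial group.
\end{thm}

Suppose that $\Gamma$ is obtained from $F$ by adding equally many generators and relators. Then Theorem~\ref{thm:alg} follows from the degree argument of Gerstenhaber and Rothaus \cite{GR} when $F/\nc{A}$ is finite. For general $A$ it follows from Howie's conjecture, whose proof was recently announced by OpenAI \cite{OAI}. The exterior of a slice disk may have $3$-handles, so we cannot assume such a presentation. In Section~\ref{sec:rep} we replace the degree by an Euler class. In Section~\ref{sec:closure} we pass from matrices to arbitrary groups by a Borsuk--Ulam argument. We use no result of \cite{OAI}, but we owe to that work the idea of playing a finite-dimensional degree argument against a group von Neumann algebra. Our treatment of quadratic inequalities is in the spirit of Agrachev \cite{Agrachev}, and the handle slides for Theorem~\ref{thm:fixed} are Markov's \cite{Markov}.

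We do not settle the decidability of concordance for links in $S^3$, or for knots. In both cases the invariant $G(L)$ is trivial.

\section{Unitary representations of parafree groups}\label{sec:rep}

In this section we prove a Borsuk--Ulam theorem with values in representations. Let $\Gamma$ and $\iota$ be as in Theorem~\ref{thm:alg}, and write $x_i$ also for $\iota(x_i)$. By Theorem~\ref{thm:IIKM} there is a finite presentation
\[
\Gamma=F^+/R=\langle x_1,\dots,x_m,y_1,\dots,y_a\mid R_1,\dots,R_b\rangle ,
\]
where $F^+$ is the free group on the $x_i$ and $y_j$. Let $M=R/[R,R]$ be the relation module.

\begin{lem}\label{lem:module}
The $\Z\Gamma$-module $M$ is stably free of rank $a$.
\end{lem}

\begin{proof}
There is an exact sequence $0\to M\to\Z\Gamma^{m+a}\to\Z\Gamma\to\Z\to0$. Since $\Gamma$ has cohomological dimension at most $2$, the module $M$ is projective. Since $\Z$ also has a finite free resolution, Schanuel's lemma shows that $M$ is stably free \cite[Chapter VIII]{Brown}. Its rank is $a$ because $\chi(\Gamma)=1-m$.
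\end{proof}

Fix $N\geq1$. Set $U=U(N)$, and let $\fu$ be its Lie algebra. We regard a point $u\in U^m\times U^a$ as a homomorphism $F^+\to U$. Then $\mR:=\Hom(\Gamma,U)$ is a compact subset of $U^m\times U^a$, invariant under conjugation by $U$.

\begin{lem}\label{lem:bundle}
There are an invariant open neighborhood $O$ of $\mR$, an equivariant smooth real vector bundle $\mE\to O$ of rank $aN^2$, and an equivariant smooth section $\Psi$ whose zero set is $\mR$. The fiber at $\rho\in\mR$ is $\Hom_\Gamma(M,\fu)$, where $\Gamma$ acts on $\fu$ by $\mathrm{Ad}\,\rho$.
\end{lem}

\begin{proof}
Near $\mR$ define $\Phi(u)=(\log u(R_j))_j\in\fu^b$. Its zero set is $\mR$.

Split the surjection $\Z\Gamma^b\to M$ given by the relators. This yields an idempotent $b\times b$ matrix $e$ over $\Z\Gamma$ with $[R_j]=\sum_le_{jl}[R_l]$ in $M$. Lift its entries to $\Z F^+$, and evaluate them in $\mathrm{Ad}\,u$ to obtain an endomorphism $e(u)$ of $\fu^b$. For $\rho\in\mR$, the map $e(\rho)$ is an idempotent with image $\Hom_\Gamma(M,\fu)$. By Lemma~\ref{lem:module} this image has dimension $aN^2$.

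Let $w_j\in R$ be a product of conjugates of the $R_l^{\pm1}$ with one factor for each term of the lifted $j$-th row of $e$. Expanding exponentials gives
\[
u(w_j)=1+(e(u)\Phi(u))_j+O(|\Phi(u)|^2).
\]
On the other hand, $R_jw_j^{-1}$ is a product of commutators of elements of $R$, so $u(R_jw_j^{-1})=1+O(|\Phi(u)|^2)$. Therefore
\begin{equation}\label{eq:quadratic}
\Phi(u)=e(u)\Phi(u)+O(|\Phi(u)|^2),
\end{equation}
uniformly near $\mR$.

Near $\mR$, let $\Pi(u)$ be the spectral projection of $e(u)$ for the eigenvalues within $1/2$ of $1$. It is real, smooth and equivariant, and it equals $e(u)$ on $\mR$. Let $\mE$ be its image, and set $\Psi=\Pi\Phi$. By \eqref{eq:quadratic} we have $|\Psi-\Phi|\leq|\Phi|/2$ on a sufficiently small invariant neighborhood $O$ of $\mR$. On $O$, the maps $\Psi$ and $\Phi$ have the same zeros.
\end{proof}

Consider a smooth section $s$ of a vector bundle, with compact zero set, near which the rank of the bundle equals the dimension of the base. Let $\#s\in\Z/2\Z$ be the number of zeros of a compactly supported transverse perturbation of $s$. We recall a standard fact from Smith theory.

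\begin{lem}\label{lem:smith}
Suppose that $s$ is equivariant under a smooth involution $\tau$ of the bundle. Let $s^\tau$ be the induced section of the fixed subbundle over the fixed submanifold. If the rank of this subbundle equals the dimension of this submanifold at each zero of $s^\tau$, then $\#s=\#s^\tau$.
\end{lem}

\begin{proof}
We make small equivariant perturbations near the zero set. First make $s^\tau$ transverse. At each of its zeros, the derivative of $s$ respects the $\pm1$-eigenspaces of $\tau$, and its block on the $(-1)$-eigenspaces is square. Adding a cut-off linear term in the normal directions makes this block invertible. The fixed zeros of $s$ are now transverse, so the other zeros form a compact set on which $\tau$ acts freely. Make them transverse by a perturbation on the quotient. They then occur in pairs.
\end{proof}

\begin{lem}\label{lem:degree}
The restriction $\Psi_0$ of $\Psi$ to $O\cap(\{1\}\times U^a)$ satisfies $\#\Psi_0=1$.
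\end{lem}

\begin{proof}
Let $\tau_j$ be conjugation by the diagonal matrix with $j$-th entry $-1$ and all other entries $1$. The subgroup fixed by $\tau_1,\dots,\tau_j$ is $K_j=U(1)^j\times U(N-j)$. Write $\fk_j$ for its Lie algebra. Over $O\cap(\{1\}\times K_j^a)$, the section $\Psi$ restricts to a section $\Psi_j$ of the subbundle fixed by $\tau_1,\dots,\tau_j$. At a zero, the fiber of this subbundle is $\Hom_\Gamma(M,\fk_j)$, which has dimension $a\dim K_j$ by Lemma~\ref{lem:module}. Hence Lemma~\ref{lem:smith} gives $\#\Psi_0=\#\Psi_1=\dots=\#\Psi_N$.

Since the $x_i$ generate $H_1(\Gamma)$, the only homomorphism from $\Gamma$ to the torus $K_N$ that kills them is trivial. So $\Psi_N$ has exactly one zero. By \eqref{eq:quadratic}, its derivative there is that of $\Phi$. This is the map $\fk_N^a\to\fk_N^b$ given by the exponent sums of the $y_l$ in the $R_j$. It is injective, again because the $x_i$ generate $H_1(\Gamma)$. The zero is therefore transverse, and $\#\Psi_N=1$.
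\end{proof}

\begin{prop}\label{prop:BU}
Let $f\colon S^d\to U^m$ and $\sigma\colon S^d\times U^a\to\R^d$ be continuous maps with $f(-\xi)=f(\xi)$ and $\sigma(-\xi,y)=-\sigma(\xi,y)$. Then there is a point $(\xi,y)$ with $(f(\xi),y)\in\mR$ and $\sigma(\xi,y)=0$.
\end{prop}

\begin{proof}
All cohomology has coefficients in $\Z/2\Z$. Pull back the Thom class of $\mE$ by $\Psi$. By excision we obtain a class in
\[
H^{aN^2}\bigl(U^m\times U^a,\,(U^m\times U^a)\setminus\mR\bigr).
\]
By Lemma~\ref{lem:degree} it evaluates to $1$ on $\{1\}\times U^a$. Since $U^m$ is connected, it does so on every slice $\{x\}\times U^a$.

Let $\alpha\in H^{aN^2}(\R P^d\times U^a)$ be its pullback under $f\times\mathrm{id}$. Then $\alpha$ vanishes on the open set where $(f(\xi),y)\notin\mR$. The map $\sigma$ is a section of the sum of $d$ copies of the tautological line bundle. Hence $w^d$ vanishes on the open set where $\sigma\neq0$, where $w$ generates $H^1(\R P^d)$. If these two open sets covered $\R P^d\times U^a$, we would have $w^d\cup\alpha=0$. But by the K\"unneth formula, $w^d\cup\alpha$ evaluates to $1$ on the fundamental class.
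\end{proof}

\section{Normal closures in parafree groups}\label{sec:closure}

This section is devoted to Theorem~\ref{thm:alg}. Set $G=F/\nc{A}$. Suppose for a contradiction that $g\in F$ is nontrivial in $G$, but that
\begin{equation}\label{eq:relation}
\iota(g)=\prod_{k=1}^c z_k^{-1}\,\iota(n_k)\,z_k\quad\text{in }\Gamma,
\end{equation}
where $n_k\in\nc{A}\subset F$ and the $z_k$ are words in $F^+$. The group $G$ need not have any nontrivial finite-dimensional representation. We shall instead find $\rho\in\mR$ and a vector $v\neq0$ such that $\rho\circ\iota$ imitates the regular representation of $G$ on the vectors $v,\rho(z_1)v,\dots,\rho(z_c)v$.

We begin with notation. Let $\lambda$ be the representation of $F$ on $\mH=\ell^2(G)$ by left translation. The function
\[
\kappa(t)=\frac{1+\sqrt{-1}\,t}{1-\sqrt{-1}\,t}
\]
maps $[-1,1]$ onto the right half of the unit circle. By Borel functional calculus there are self-adjoint contractions $H_i$, commuting with right translations, such that $\kappa(H_i)^2=\lambda(x_i)$. Embed $F$ in the free group $F'$ on $s_1,\dots,s_m$ by $x_i=s_i^2$, and extend $\lambda$ by $\lambda(s_i)=\kappa(H_i)$.

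Since $\lambda(g)\neq1$, there is $\delta>0$ such that the spectral subspace $\mH_0$ of $\lambda(g)$ for $\{z:|z-1|\geq\delta\}$ is nonzero. Choose a finite set $T$ of reduced words in $F'$ which contains $1,g,n_1,\dots,n_c$ and is closed under deleting the first letter. Set $I=\{0,\dots,c\}\times T$ and $q=|I|$, and define
\[
\mP:=\bigl\{(\lambda(t)\zeta_k)_{(k,t)\in I}\ \big|\ \zeta_0\in\mH_0,\ \zeta_1,\dots,\zeta_c\in\mH\bigr\}\subset\mH^I .
\]
This is a closed subspace invariant under right translations, and it is isomorphic to $\mH_0\oplus\mH^c$. Its von Neumann dimension \cite[Section 1.1]{Luck} therefore satisfies
\begin{equation}\label{eq:dim}
\dim_G\mP=c+\dim_G\mH_0>c .
\end{equation}

For a family $\xi=(\xi_\alpha)_{\alpha\in I}$ of vectors in a Hilbert space, let $\Gr(\xi)=(\langle\xi_\alpha,\xi_\beta\rangle)$ be its Gram matrix. Inner products are linear in the first variable. A Hermitian $I\times I$ matrix $S$ acts on such families, and $\langle S\xi,\xi\rangle=\tr(S\Gr(\xi))$. Let $\mC$ be the closed convex cone generated by the matrices $\Gr(\eta)$ with $\eta\in\mP$. If $\Gr(\xi)\in\mC$, then $\xi$ satisfies every inequality $\langle S\xi,\xi\rangle\geq0$ that holds on $\mP$. In particular,
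\begin{equation}\label{eq:imitate}
\xi_{k,n_k}=\xi_{k,1}\quad(1\leq k\leq c),\qquad
\|\xi_{0,g}-\xi_{0,1}\|\geq\delta\|\xi_{0,1}\| .
\end{equation}

Now take $N=q^2+1$. For $\xi\in(\C^N)^I$ and an $m$-tuple $B=(B_i)$ of Hermitian contractions of $\C^N$, set
\[
D(\xi,B):=\sum\bigl\|\xi_{k,s_it}-\xi_{k,t}-\sqrt{-1}\,B_i(\xi_{k,s_it}+\xi_{k,t})\bigr\|^2 .
\]
The sum is over all $k$, $i$ and $t$ with $t,s_it\in T$. A summand vanishes exactly when $\xi_{k,s_it}=\kappa(B_i)\xi_{k,t}$.

\begin{lem}\label{lem:compress}
If $\Gr(\xi)\in\mC$, then $D(\xi,B)=0$ for some $B$.
\end{lem}

\begin{proof}
Write $\Gr(\xi)$ as a limit of matrices $\Gr(\eta)$, where each $\eta$ is a finite direct sum of elements of $\mP$. Let $H_i$ act diagonally on these sums. Then
\begin{equation}\label{eq:moments}
\langle\eta_{k,s_it}-\eta_{k,t},\,\eta_\beta\rangle=\sqrt{-1}\,\langle H_i(\eta_{k,s_it}+\eta_{k,t}),\,\eta_\beta\rangle\qquad(\beta\in I).
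\end{equation}
The Hermitian matrices $(\langle H_i\eta_\alpha,\eta_\beta\rangle)$ lie between $-\Gr(\eta)$ and $\Gr(\eta)$. Along a subsequence they converge to matrices $J_i$ with $-\Gr(\xi)\leq J_i\leq\Gr(\xi)$. Hence the rule $\langle B_i\xi_\alpha,\xi_\beta\rangle=(J_i)_{\alpha\beta}$ defines a Hermitian contraction $B_i$ of the span of the $\xi_\alpha$. Extend it by zero to $\C^N$. Each vector whose norm appears in $D(\xi,B)$ lies in this span. By the limit of \eqref{eq:moments} it is also orthogonal to the span, so it is zero.
\end{proof}

The next lemma shows that the condition $\Gr(\xi)\in\mC$ can be enforced by few enough odd equations.

\begin{lem}\label{lem:odd}
There is a continuous odd map $\theta\colon(\C^N)^I\to\C^{(q-c-1)N+q^2}$ such that $\theta(\xi)=0$ implies $\Gr(\xi)\in\mC$.
\end{lem}

\begin{proof}
Give the Hermitian matrices the trace inner product. Define $S=S(\xi)$ so that $\Gr(\xi)+S$ is the point of $\mC$ nearest to $\Gr(\xi)$. Then $S$ is continuous and even in $\xi$. Since $\mC$ is a closed convex cone,
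\begin{equation}\label{eq:cone}
\tr(SC)\geq0\quad(C\in\mC),\qquad\langle S\xi,\xi\rangle=-\tr(S^2).
\end{equation}

Let $V\subset\C^I$ be the sum of the negative eigenspaces of $S$. By the first part of \eqref{eq:cone}, the subspace $V\otimes\mH$ of $\mH^I$ meets $\mP$ only in $0$. Hence $\dim V+\dim_G\mP\leq q$. By \eqref{eq:dim}, the integer $\dim V$ is at most $\nu:=q-c-1$.

Write $S=S_+-S_-$ for the decomposition into positive and negative parts, and regard $\xi$ as a $q\times N$ matrix. Then $S_-\xi$ depends continuously on $\xi$ and has rank at most $\nu$. The $q\times N$ matrices of rank at most $\nu$ form an algebraic cone of complex dimension $\nu(N+q-\nu)\leq\nu N+q^2$. So the kernel of a generic linear map $\ell\colon(\C^N)^I\to\C^{\nu N+q^2}$ meets this cone only in $0$.

Set $\theta(\xi)=\ell(S_-\xi)$. If $\theta(\xi)=0$, then $S_-\xi=0$, and hence $\langle S\xi,\xi\rangle\geq0$. The second part of \eqref{eq:cone} now gives $S=0$.
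\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
For $\varepsilon>0$, let $B^\varepsilon(\xi)$ minimize
\[
D(\xi,B)+\varepsilon\sum_i\tr(B_i^2)
\]
over the compact convex set of $m$-tuples of Hermitian contractions. This function is strictly convex in $B$. The minimizer is therefore unique, and it is continuous and even in $\xi$. By Lemma~\ref{lem:compress},
\begin{equation}\label{eq:defect}
D(\xi,B^\varepsilon(\xi))\leq\varepsilon mN\qquad\text{whenever }\Gr(\xi)\in\mC .
\end{equation}

For $\xi$ in the unit sphere $S^{2qN-1}\subset(\C^N)^I$ and $y\in U^a$, define
\begin{align*}
f(\xi)&=\bigl(\kappa(B_i^\varepsilon(\xi))^2\bigr)_{i=1}^m,\\
\sigma(\xi,y)&=\Bigl(\theta(\xi),\ \bigl(\xi_{k,1}-z_k(f(\xi),y)\,\xi_{0,1}\bigr)_{k=1}^c\Bigr).
\end{align*}
Here $z_k(f(\xi),y)\in U$ is the value of the word $z_k$. The map $f$ is even, and $\sigma$ is odd in $\xi$. The target of $\sigma$ has complex dimension
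\[
(q-c-1)N+q^2+cN=qN-1,
\]
so it embeds in $\R^{2qN-1}$. Proposition~\ref{prop:BU} gives a zero $(\xi,y)$ of $\sigma$ with $(f(\xi),y)\in\mR$.

Let $\varepsilon\to0$ and pass to a convergent subsequence. By Lemma~\ref{lem:odd} and \eqref{eq:defect}, we obtain a unit vector $\xi$, a tuple $B$ and a representation $\rho\in\mR$ such that
\[
\Gr(\xi)\in\mC,\qquad D(\xi,B)=0,\qquad\rho(x_i)=\kappa(B_i)^2,\qquad\xi_{k,1}=\rho(z_k)\xi_{0,1}\quad(1\leq k\leq c).
\]
Let $\rho'$ be the representation of $F'$ with $\rho'(s_i)=\kappa(B_i)$. It agrees with $\rho\circ\iota$ on $F$. Since $D(\xi,B)=0$, induction on word length gives $\xi_{k,t}=\rho'(t)\xi_{k,1}$ for all $(k,t)\in I$. Thus every entry of $\xi$ has the same norm as $v:=\xi_{0,1}$, and so $v\neq0$.

By the first part of \eqref{eq:imitate}, $\rho(\iota(n_k))$ fixes $\rho(z_k)v$. Hence every factor in \eqref{eq:relation} fixes $v$, and $\rho(\iota(g))v=v$. By the second part of \eqref{eq:imitate}, $\|\rho(\iota(g))v-v\|\geq\delta\|v\|>0$. This is the desired contradiction.
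\end{proof}

\section{Links associated with presentations}

We now turn to the topological statements. Locally flat surfaces have normal bundles \cite[Section 9.3]{FQ}, so their exteriors are compact manifolds.

\begin{lem}\label{lem:free}
Let $L$ be an $m$-component link, and set $\pi=\pi_1(E(L))$. The kernel of any epimorphism $\pi\to F$ is $\gamma_\omega\pi$.
\end{lem}

\begin{proof}
Since $H_1(\pi)\cong\Z^m$, a section $F\to\pi$ is an isomorphism on $H_1$. It is therefore surjective on each lower central quotient, where it is also split injective. So the kernel lies in $\gamma_\omega\pi$. The reverse inclusion holds because $\gamma_\omega F=1$.
\end{proof}

\begin{lem}\label{lem:top}
Let $E\to X$ be a map of compact connected manifolds that is an isomorphism on $H_1$ and surjective on $H_2$. Set $\pi=\pi_1(E)$ and $\pi'=\pi_1(X)$, and suppose that $\pi/\gamma_\omega\pi$ is free. Then for every $A\subset\pi$, the map
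\[
(\pi/\gamma_\omega\pi)/\nc{A}\longrightarrow(\pi'/\gamma_\omega\pi')/\nc{A}
\]
is injective.
\end{lem}

\begin{proof}
The map $\pi\to\pi'$ is also an isomorphism on $H_1$ and surjective on $H_2$. By Stallings' theorem \cite{Stallings}, it induces isomorphisms of all lower central quotients. Hence $\pi'/\gamma_\omega\pi'$ is a finitely generated parafree group, and Theorem~\ref{thm:alg} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inv}]
Let $W$ be the contractible manifold or the homology cobordism in question, and let $X\subset W$ be the exterior of the disks or annuli. For disks, $H_1(X)$ is free on the meridians and $H_2(X)=0$. For annuli, the Mayer--Vietoris sequence gives $H_*(X,E(L))=0$. In both cases, Lemmas~\ref{lem:free} and \ref{lem:top} show that $G(L)$ injects into
\[
Q:=\bigl(\pi_1(X)/\gamma_\omega\pi_1(X)\bigr)\big/\nc{\text{meridians}} .
\]
The group $Q$ is a quotient of $\pi_1(W)$, and the image of $G(L)$ in it is the image of $\pi_1(Y)$.

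In (1), $W$ is simply connected, so $Q$ and $G(L)$ are trivial. In (2), both $\pi_1(Y)$ and $\pi_1(Y')$ surject onto $Q$. Applying the argument at both ends gives $G(L)\cong Q\cong G(L')$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:real}]
Draw disjoint framed knots $C_1,\dots,C_m$ in the boundary of $\natural^m(S^1\times B^3)$ that represent $r_1,\dots,r_m$. Attach $2$-handles along them, and call the result $W_P$. Then $\pi_1(W_P)\cong G$. Since $P$ is balanced and $G$ is perfect, $W_P$ is a homology ball. Let $L_P\subset\partial W_P$ consist of the belt circles of the $2$-handles. They bound the cocores, and a surgery diagram for $(\partial W_P,L_P)$ can be computed from $P$.

The exterior $E(L_P)$ is the exterior of $\bigcup_jC_j$ in $\#^m(S^1\times S^2)$. Inclusion gives an epimorphism $\pi_1(E(L_P))\to F$, which sends the $j$-th meridian of $L_P$ to a conjugate of $r_j^{\pm1}$. By Lemma~\ref{lem:free}, $G(L_P)\cong G$. The meridians of the $C_j$ lie in the kernel, so they are null-homologous in $E(L_P)$. They are thus the preferred longitudes of $L_P$, and the zero surgery is $\#^m(S^1\times S^2)$.
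\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Perfectness can be decided from a presentation. Enumerate the two-generator, two-relator presentations $P_n$ of perfect groups, and set $L_n=L_{P_n}$. Proposition~\ref{prop:real} gives (1).

If $P_n$ presents the trivial group, then $W_{P_n}$ is contractible, and $L_n$ is smoothly slice. Otherwise $G(L_n)\neq1$, and by Theorem~\ref{thm:inv} the link $L_n$ is neither slice nor concordant to a link in $S^3$. This proves (2). Every presentation of the trivial group with two generators and two relators occurs among the $P_n$, so (3) follows from Theorem~\ref{thm:TR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Write $Z=\#^2(S^2\times S^2)$ as the union of $X_0$ and $Z_1=\natural^3(S^1\times B^3)$. We draw their common boundary as zero surgery on a three-component trivial link.

Let $\langle x_1,x_2\mid r_1,r_2\rangle$ present a perfect group $G$. Consider the tuple of relators $(r_1,r_2,x_3,1,1)$ on $x_1,x_2,x_3$. A {\it move} permutes the entries, inverts one, or multiplies one by a conjugate of another. By a computable sequence of moves we reach a tuple whose exponent vectors $v_1,\dots,v_5$ are
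\[
(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,1,0),\quad(1,0,1).
\]
Represent its entries by disjoint knots $C_1,\dots,C_5\subset\partial X_0$, and let $\mu_j$ be a meridian of $C_j$. We show that these ten knots bound disjoint smooth disks if $G=1$, and bound no disjoint locally flat disks if $G\neq1$. Theorem~\ref{thm:TR} then finishes the proof.

Suppose that $G=1$. Moves turn the last two entries of $(r_1,r_2,x_3,1,1)$ into $x_1$ and $x_2$, and then erase $r_1$ and $r_2$. So our tuple is related by moves to $(x_1,x_2,x_3,1,1)$.

Give each $C_j$ an even framing and each $\mu_j$ the framing $0$. Handle slides preserve the property of bounding disjoint smooth disks that induce the framings. As in Markov's argument (see \cite[Section 5.1]{GS}), slides over the $\mu_j$ realize all crossing changes among the $C_j$ and all even changes of their framings. Sliding $C_i$ over $C_j$, and then $\mu_j$ over $\mu_i$, realizes a multiplication.

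It therefore suffices to treat the standard link for $(x_1,x_2,x_3,1,1)$, with all framings $0$. For $j\leq3$, the knot $C_j$ bounds the cocore of the $j$-th copy of $S^2\times D^2$, and $\mu_j$ bounds a disk in a $2$-sphere of $\partial X_0$ dual to $C_j$. The other four components form two split Hopf links. Each of these bounds disjoint disks in one summand $S^2\times S^2$.

Conversely, suppose that the ten knots bound disjoint locally flat disks. The union of $Z_1$ and neighborhoods of the disks is a $2$-handlebody $Z_2\subset Z$ with $\pi_1(Z_2)\cong G$ and $b_2(Z_2)=7$. Its intersection form has rank at most $b_2(Z)=4$. Hence $b_1(\partial Z_2)\geq3$. The surgery matrix of $\partial Z_2$ is
\[
\begin{pmatrix}0&V^T&0\\V&\Lambda&1\\0&1&\Delta\end{pmatrix},
\]
where $V$ has rows $v_j$, the matrix $\Lambda$ is the framed linking matrix of the $C_j$, and $\Delta$ is the diagonal matrix of the framings of the $\mu_j$.

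Each framing of a $\mu_j$ is the self-intersection number of a sphere in $Z$, so $\Delta$ is even. Thus $1-\Lambda\Delta$ is congruent to the identity modulo $2$, and in particular is invertible over the rationals with odd denominator. Eliminating the last two blocks, we see that the surgery matrix has the same nullity as the $3\times3$ matrix $V^T\Delta(1-\Lambda\Delta)^{-1}V$. This matrix must therefore vanish. If $\Delta\neq0$, divide by the largest power of $2$ that divides $\Delta$ and reduce modulo $2$. This gives a nontrivial linear relation among the five matrices $v_j^Tv_j$, which are independent modulo $2$. Hence $\Delta=0$.

Surgery on the $0$-framed meridian $\mu_j$ cancels surgery on $C_j$, so $\partial Z_2\cong\#^3(S^1\times S^2)$. Consequently the intersection form of $Z_2$, modulo its radical, is unimodular of rank $4$. It follows that $H_2(Z_2)\to H_2(Z)$ is surjective. Let $X$ be the closure of $Z\setminus Z_2$. Since $H_1(Z_2)=0$, excision gives $H_j(X,\partial X)=H_j(Z,Z_2)=0$ for $j\leq2$.

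Now apply Lemma~\ref{lem:top} to $\partial X\to X$, taking for $A$ the kernel of the surjection $\pi_1(\partial Z_2)\to\pi_1(Z_2)\cong G$. It shows that $G$ injects into a quotient of $\pi_1(X)/\nc{A}$. By van Kampen's theorem, $\pi_1(X)/\nc{A}\cong\pi_1(Z)=1$. Hence $G=1$.
\end{proof}

\end{document}
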